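\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ALG}{\operatorname{ALG}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\Sweep}{\textsc{Sweep}}
\newcommand{\nS}{\overline{S}}

\title{Randomized 2-Server: Does a Coin Help in Every Metric?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study randomized algorithms for the $2$-server problem, in which two servers
travel through a metric space to serve an online sequence of requests. The best
deterministic competitive ratio is exactly $2$. Randomization is known to give a
smaller ratio on the line, on trees, and in a few other spaces. Whether it does
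so in general metrics is a long-standing open problem.

We show that it does: there is an explicit randomized algorithm that is
$(2-10^{-10})$-competitive in every metric space. We first identify a class of
\emph{balanced} fractional algorithms, all of which are $2$-competitive. Next, we
observe that each request orders the fractional server mass along a line,
whatever the metric is. Sweeping this line, with a slight imbalance that depends
on the mass left behind, gives a fractional algorithm with ratio below $2$.
Finally, we round this algorithm at no loss.
\end{abstract}

\section{Introduction}

An instance of the $k$-server problem consists of a metric space, $k$ servers
placed in it, and a sequence of requested points. The requests are revealed one
at a time, and each has to be visited by a server before the next is revealed.
An algorithm pays the total distance that its servers travel, and it is compared
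with the cheapest solution that knows the whole sequence.

The problem is due to Manasse, McGeoch, and Sleator~\cite{MMS}. They proved that
no deterministic algorithm has a ratio below $k$ in a space with more than $k$
points, and they matched this bound for $k=2$. For general $k$, Koutsoupias and
Papadimitriou~\cite{KP} obtained the ratio $2k-1$, and a recent preprint of
Coester, Koutsoupias, and Zbysi\'nski~\cite{CKZ} obtains $k$. For large $k$,
randomization helps a great deal: the worst-case ratio is $\Omega(\log^2k)$
by~\cite{BCR} and $O(\log^2 k)$ by the recent preprint~\cite{OAI}. These bounds
are asymptotic, and they leave the smallest case undecided.

\begin{quote}
\emph{Is there a randomized $2$-server algorithm whose competitive ratio, over
all metric spaces, is less than $2$?}
\end{quote}

Bartal, Chrobak, and Larmore~\cite{BCL} already described this question as
long-standing when they answered it for the line, with the ratio $155/78$. Bang,
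Bein, and Larmore~\cite{BBL} lowered the ratio on the line to $1.901$, and Bein
and Larmore~\cite{BL} reached $1.94$ on trees. Ratios below $2$ are also known
for uniform metrics~\cite{FKL}, three-point spaces~\cite{KMMO,LR}, and cross
polytope spaces~\cite{BIKLO}. The best lower bound is
$1+e^{-1/2}\approx1.606$~\cite{CLLR}. To our knowledge, the best upper bound for
general metrics has remained the deterministic bound of~\cite{MMS}. In this paper
we answer the question affirmatively.

\subsection{The Randomized Model}

We use the standard oblivious adversary, which knows the algorithm but fixes the
request sequence $\rho$ before any coin is tossed. Let $\ALG(\rho)$ be the cost
of the algorithm and $\OPT(\rho)$ the offline optimum from the same initial
positions. The algorithm is \emph{$c$-competitive} if
$\E[\ALG(\rho)]\le c\cdot\OPT(\rho)+c_0$ for all $\rho$, where $c_0$ does not
depend on $\rho$. Obliviousness is essential, since no ratio below $2$ is
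possible against an adaptive adversary (see~\cite{BE}). We assume nothing about
the metric. In particular, it may be infinite and unbounded.

\subsection{Our Results}

Throughout the paper, $D$ is the initial distance between the two servers.

\begin{theorem}\label{thm:main}
There is a randomized online algorithm for the $2$-server problem such that, in
every metric space and for every request sequence $\rho$,
\[
\E[\ALG(\rho)]\le(2-10^{-10})\,\OPT(\rho)+D .
\]
\end{theorem}

We have chosen the constants to keep the proof short. The theorem does not
determine the optimal ratio, and on lines and trees the algorithms cited above
have better ratios.

Our route resembles that of Dehghani, Ehsani, Hajiaghayi, Liaghat, and
Seddighin~\cite{DEHLS} on stochastic $k$-server. They first fix a deterministic
trajectory of fractional server mass. They then decide where the real servers go
by sweeping the mass from left to right and cutting it at prescribed amounts. On
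the line this is lossless, as T\"urkoglu~\cite{Tur} had also observed. In a
general metric they pass through tree embeddings and lose a factor $O(\log n)$,
which we cannot afford. We show that, for two servers, \emph{every request
supplies its own line}. If the previous request is $r$ and the new one is $s$, we
place the mass at $x$ at the coordinate $\frac12(d(x,r)+d(x,s)-d(r,s))$. We sweep
this line to choose the mass that serves $s$, and our potential function is an
integral of cumulative mass along a line of the same kind.

The proof has three ingredients. The first is a structural result. Each step of a
fractional algorithm has two associated quantities, one for the mass that is
fetched and one for the mass that is left in place. We call the algorithm
\emph{balanced} if they agree in every step (see Section~\ref{sec:prelim}).

\begin{theorem}\label{thm:balanced}
Every balanced fractional $2$-server algorithm is $2$-competitive in every
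metric.
\end{theorem}

This is the classical potential argument for two servers~\cite{CDRS,CL}, applied
to the whole mass at once. Its value for us is that it does not prescribe
\emph{which} mass is fetched. The second ingredient, and our main contribution,
exploits this freedom.

\begin{theorem}\label{thm:frac}
There is a fractional $2$-server algorithm, \Sweep, whose cost in every metric is
at most $(2-10^{-10})\OPT(\rho)+D$.
\end{theorem}

For intuition, suppose that the requests oscillate between two nearby points
while one server is far away. This is ski rental. A balanced algorithm fetches
the far mass at a rate proportional to the amount that is still far. Its ratio is
$2$ if the oscillation stops almost at once, and also if it lasts very long.
\Sweep{} is slightly slower while most of the mass is far, and slightly faster
afterwards, which helps in both cases. The order along the line is what gives
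``the mass that is still far'' a meaning in an arbitrary metric.

The third ingredient is rounding, which is elementary for two servers.

\begin{theorem}[standard; cf.~\cite{BCL}]\label{thm:round}
For every fractional $2$-server algorithm there is a randomized algorithm with
the same expected cost on every request sequence.
\end{theorem}

Theorem~\ref{thm:main} is the combination of Theorems~\ref{thm:frac}
and~\ref{thm:round}. It has the following consequence for stochastic inputs, with
arbitrary correlations between the requests.

\begin{corollary}
For every finitely supported distribution on request sequences, some
deterministic online algorithm has expected cost at most
$(2-10^{-10})\,\E[\OPT(\rho)]+D$.
\end{corollary}
\begin{proof}
Average Theorem~\ref{thm:main} over $\rho$, and fix an outcome of the coins that
is no worse than the average.
\end{proof}

\subsection{Further Related Work}

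The closest earlier results are those for the line and for
trees~\cite{BCL,BBL,BL}. They also split the servers into fractions, and they use
nonlinear functions of the server mass in their potentials. Their arguments rely
on the line or tree structure of the space. The memoryless $2$-competitive rule
known as \textsc{Random Slack}~\cite{CDRS,CL} is one particular balanced
algorithm, and we use a small multiple of it as the first stage of \Sweep. The
idea of starting slowly and accelerating is that of the optimal randomized ski
rental strategy of Karlin, Manasse, McGeoch, and Owicki~\cite{KMMO}. For general
background we refer to the book of Borodin and El-Yaniv~\cite{BE}.

\section{Preliminaries}\label{sec:prelim}

Let $d$ be the metric. The servers start at $r_0$ and $x_0$, so $D=d(r_0,x_0)$,
and the requests are $r_1,\dots,r_T$. We consider solutions that serve each
request by moving one server to it, possibly by distance zero. Some optimal
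offline solution has this form~\cite{MMS}, and we fix one and call it $\OPT$.

After step $t$, the server that served $r_t$ is \emph{active} and the other one
is \emph{idle}. Initially the server at $r_0$ is active. There are two ways to
serve $r_t$ when the idle server is at $x$.
\begin{itemize}
\item \emph{Keep:} move the active server, at cost $d(r_{t-1},r_t)$. The idle
position remains $x$.
\item \emph{Switch:} move the idle server, at cost $d(x,r_t)$. The idle position
becomes $r_{t-1}$.
\end{itemize}
We write $y_t$ for the idle position of $\OPT$ after step $t$, so $y_0=x_0$.

A \emph{fractional algorithm} replaces the idle position by a finitely supported
probability measure $\mu_t$, where $\mu_0$ is the unit mass at $x_0$. In step $t$
it chooses, as a deterministic function of $r_1,\dots,r_t$, a fraction
$p_t(x)\in[0,1]$ for each $x$ in the support of $\mu_{t-1}$. That fraction of the
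mass at $x$ switches, and the rest keeps. Each piece of mass pays and changes its
position as described above.

When we discuss one step we drop the time index. We write $r=r_{t-1}$, $s=r_t$,
$\ell=d(r,s)$, $y=y_{t-1}$ and $p=p_t$, and a prime marks a value after the step.
Let $X$ have law $\mu_{t-1}$, and let $S$ be an event with
$\Pr[S\mid X=x]=p(x)$. Put $X'=r$ on $S$ and $X'=X$ on its complement $\nS$. Then
$X'$ has law $\mu_t$, and the cost of the step is
$\E[d(X,s)\one_S+\ell\,\one_{\nS}]$.

For a point $x$ define
\[
\alpha(x)=\frac{d(x,r)+d(x,s)-\ell}{2},\qquad
\beta(x)=\frac{d(x,r)+\ell-d(x,s)}{2}.
\]
These are the legs at $x$ and at $r$ of the tripod spanned by $x$, $r$ and $s$.
The triangle inequality gives
\begin{equation}\label{eq:legs}
\alpha(x)\ge0,\qquad 0\le\beta(x)\le\ell,\qquad \alpha(x)+\beta(x)=d(x,r).
\end{equation}
The two quantities associated with the step are
\[
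a=\E[\alpha(X)\one_S],\qquad b=\E[\beta(X)\one_{\nS}].
\]
The algorithm is \emph{balanced} if $a=b$ in every step. For example,
\textsc{Random Slack} uses $p(x)=\beta(x)/d(x,r)$ and is balanced.

Finally, let $\omega$ be the cost of $\OPT$ in the step. Let $I=\beta(y)$ if
$\OPT$ keeps, and $I=\alpha(y)$ if it switches. In both cases $I\ge0$.

\section{Structural Characterization}\label{sec:structure}

In this section we express the cost of an arbitrary fractional algorithm through
$a$ and $b$, and we relate these to the moves of $\OPT$.

\begin{lemma}\label{lem:cost}
The cost of a step of a fractional algorithm is
$2(a+b)+\E[d(X',s)]-\E[d(X,r)]$. Similarly, $\omega=2I+d(y',s)-d(y,r)$.
\end{lemma}
\begin{proof}
Keeping at $x$ costs $\ell=2\beta(x)+d(x,s)-d(x,r)$, and the new idle position is
$x$. Switching from $x$ costs $d(x,s)=2\alpha(x)+d(r,s)-d(x,r)$, and the new idle
position is $r$. Taking expectations gives the first claim, and taking $x=y$
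gives the second.
\end{proof}

We measure how far a point is from lying between the servers of $\OPT$ by its
\emph{detour}
\[
h(x)=\frac{d(x,r)+d(x,y)-d(r,y)}{2}\ \ge 0 .
\]
Since $d(x,y)\ge d(x,r)-d(r,y)$, we have
\begin{equation}\label{eq:detour}
d(x,r)\le h(x)+d(r,y).
\end{equation}
Let $H=h(X)$, and let $H'$ be the detour of $X'$ with respect to the new pair
$s,y'$. We write $H_t$ for the detour after step $t$, so $H_0=0$. Also put
$\sigma(x)=d(x,y)+d(y,s)-d(x,s)\ge0$.

\begin{lemma}\label{lem:evolve}
The following hold in every step.
\begin{enumerate}
\item[(i)] If $\OPT$ keeps, then $H'=I+Y$, where $Y=(H-\beta(X))\one_{\nS}$.
Consequently,
\[
a+b+2\,\E[H'-H]=2I+(a-b)-2\,\E[H\one_S].
\]
\item[(ii)] If $\OPT$ switches, then $H'=\alpha(X)\one_{\nS}$ and
$\alpha(X)=H+I-\sigma(X)/2$. Consequently,
\[
a+b+2\,\E[H'-H]=2I-(a-b)-\E[\sigma(X)].
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In case (i) we have $y'=y$. On $S$ the new detour is
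$\frac12(\ell+d(r,y)-d(s,y))=\beta(y)$. On $\nS$ it is
$\frac12(d(X,s)+d(X,y)-d(s,y))=H-\beta(X)+\beta(y)$. Hence $H'=I+Y$, and
$\E[H'-H]=I-b-\E[H\one_S]$.

In case (ii) we have $y'=r$. The new detour is $0$ on $S$ and $\alpha(X)$ on
$\nS$. Expanding the definitions gives $\alpha(x)=h(x)+\alpha(y)-\sigma(x)/2$.
Hence $\E[H'-H]=I-\E[\sigma(X)]/2-a$.
\end{proof}

The next lemma turns an inequality for single steps into a competitive ratio.

\begin{lemma}\label{lem:sum}
Let $0\le\eps\le1$ and $\eta\ge0$. Suppose that numbers $\Phi_0,\dots,\Phi_T$
satisfy $\Phi_0=0$ and $\Phi_T\ge\E[H_T]$, and that in every step
\begin{equation}\label{eq:step}
(1+\eps)(a+b)+\Phi'-\Phi\le2I+\eta\,\omega .
\end{equation}
Then the fractional algorithm has cost
$\ALG\le\frac{2+2\eta}{1+\eps}\OPT+D$.
\end{lemma}
\begin{proof}
Let $N$ be the sum of $a+b$ over all steps, and let $L=d(r_T,y_T)$. By
Lemma~\ref{lem:cost} and~\eqref{eq:detour},
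\[
\ALG\le 2N+\Phi_T+L-D,\qquad \OPT=2\sum_t I_t+L-D .
\]
Summing~\eqref{eq:step} therefore gives
$(1+\eps)N+\Phi_T+L\le(1+\eta)\OPT+D$. Since $\Phi_T+L\ge0$ and
$1\le1+\eps\le2$,
\[
(1+\eps)\ALG\le2\big((1+\eps)N+\Phi_T+L\big)-D\le(2+2\eta)\OPT+D .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
If $a=b$, then Lemma~\ref{lem:evolve} gives~\eqref{eq:step} with
$\Phi=2\E[H]$ and $\eps=\eta=0$.
\end{proof}

Lemma~\ref{lem:evolve} offers two further resources. The imbalance $a-b$ enters
its two cases with opposite signs, so it transfers a gain or a loss from one case
to the other. Moreover, we have not yet used the terms $-2\E[H\one_S]$ and
$-\E[\sigma(X)]$. The next section uses both.

\section{Fractional Solutions}\label{sec:frac}

In this section we define \Sweep{} and prove Theorem~\ref{thm:frac}. We fix
\[
\theta=10^{-2},\qquad \kappa=10^{-4},\qquad \eps=10^{-9}.
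\]

\subsection{Weighing Mass Along a Line}

For $u\in[0,1]$ let
\[
W(u)=\tfrac12\ln(1+3000u)-4u .
\]
This function is concave, $W(0)=0$, and $W(1)>0$ because $e^8<3001$. Hence
$0\le W\le5$ on $[0,1]$. Its derivative satisfies $|W'|\le1500$ and
\begin{equation}\label{eq:W}
W'(u)+4=\frac{1500}{1+3000u}>0,\qquad u\,\big(W'(u)+4\big)\le\frac12 .
\end{equation}
For a real random variable $Z$ with finite support and a real number $\tau$, let
\[
\Psi(Z,\tau)=\int_\tau^\infty W\big(\Pr[Z>z]\big)\,dz .
\]

\begin{lemma}\label{lem:psi}
For all such $Z,\widetilde Z$ on a common probability space and all
$\tau,\widetilde\tau$:
\begin{enumerate}
\item[(i)] $\Psi(Z+c,\tau)\ge\Psi(Z,\tau)$ for every constant $c\ge0$;
\item[(ii)] $|\Psi(Z,\tau)-\Psi(Z,\widetilde\tau)|\le5\,|\tau-\widetilde\tau|$;
\item[(iii)] $|\Psi(Z,\tau)-\Psi(\widetilde Z,\tau)|
\le1500\,\E\big|(Z-\tau)^+-(\widetilde Z-\tau)^+\big|
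\le1500\,\E|Z-\widetilde Z|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from $\Psi(Z+c,\tau)=\Psi(Z,\tau-c)$ and $W\ge0$. Part (ii)
follows from $0\le W\le5$. For (iii), the bound on $W'$ shows that the difference
is at most
\[
1500\,\E\int_\tau^\infty\big|\one_{Z>z}-\one_{\widetilde Z>z}\big|\,dz
=1500\,\E\big|(Z-\tau)^+-(\widetilde Z-\tau)^+\big| .\qedhere
\]
\end{proof}

\subsection{The Algorithm}

On a request $s$, \Sweep{} selects the switching mass in two stages.
\begin{itemize}
\item \emph{Stage 1.} From each point $x\ne r$, select the fraction
$\kappa\beta(x)/d(x,r)$ of its mass.
\item \emph{Stage 2.} Place the unselected mass of each point $x$ on the real
line at $\alpha(x)$, breaking ties in a fixed order. Sweep from left to right and
select the first $v$ units of mass, splitting an atom if necessary.
\end{itemize}
Let $S_1$ and $S_2$ be the disjoint events that $X$ is selected in the two
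stages, so $S=S_1\cup S_2$. Every value of $v$ determines $a$, $b$, and
\[
\Delta=\Psi\big(\alpha(X)\one_{\nS},\,\theta\ell\big)
-\Psi\big(\alpha(X),\,\theta\ell\big).
\]
\Sweep{} takes the smallest $v$ for which
\begin{equation}\label{eq:rule}
a-b=\eps\,(a+b-\Delta).
\end{equation}
All these quantities depend only on $\mu_{t-1}$, $r$ and $s$, so the algorithm is
online. By Lemma~\ref{lem:psi}(iii), every $v$ satisfies
\begin{equation}\label{eq:Delta}
|\Delta|\le1500\,a .
\end{equation}

\begin{lemma}
Equation~\eqref{eq:rule} has a smallest solution $v\in[0,1-\Pr[S_1]]$.
\end{lemma}
\begin{proof}
The function $F(v)=(1-\eps)a-(1+\eps)b+\eps\Delta$ is continuous, and its zeros
are the solutions. At $v=0$, \eqref{eq:legs} gives $a\le\kappa\,\E[\beta(X)]$ and
$b\ge(1-\kappa)\E[\beta(X)]$. Thus $F(0)\le2a-b\le0$ by~\eqref{eq:Delta}. At the
other endpoint all the mass switches, so $b=0$ and $F\ge(1-1501\eps)a\ge0$.
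\end{proof}

The following lemma is the only place where the order of the sweep and the shape
of $W$ matter.

\begin{lemma}\label{lem:key}
In every step of \Sweep, $2(a+b)-\Delta\le0.7\,\ell$.
\end{lemma}
\begin{proof}
Let $u=\Pr[\nS]$ be the mass that keeps. By~\eqref{eq:legs}, $b\le u\ell$.
By~\eqref{eq:rule} and~\eqref{eq:Delta}, $|a-b|\le\eps(1501a+b)$. It follows that
\begin{equation}\label{eq:ab}
a\le1.001\,b\le1.001\,u\ell,\qquad b-a\le0.001\,\ell .
\end{equation}
Write $\alpha$ for $\alpha(X)$. Let $a_i=\E[\alpha\one_{S_i}]$ for $i=1,2$, so
$a=a_1+a_2$. We bound the contributions of the two stages to $-\Delta$
separately.

For Stage 1, \eqref{eq:legs} gives $a_1\le\kappa\ell$, and
Lemma~\ref{lem:psi}(iii) gives
\begin{equation}\label{eq:stage1}
\Psi(\alpha,\theta\ell)-\Psi(\alpha\one_{\overline{S_1}},\theta\ell)\le1500\,a_1 .
\end{equation}

For Stage 2, fix $z\ge\theta\ell$, and put $G(z)=\Pr[\alpha>z,\ \nS]$ and
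$m(z)=\Pr[\alpha>z,\ S_2]$. Suppose that $m(z)>0$. Then the sweep has passed $z$,
so all the mass that keeps lies to the right of $z$, and $G(z)=u$. By concavity,
\[
W\big(G(z)+m(z)\big)-W\big(G(z)\big)\le W'(u)\,m(z).
\]
This also holds when $m(z)=0$. Integrating over $z\ge\theta\ell$, we obtain
\begin{equation}\label{eq:stage2}
\Psi(\alpha\one_{\overline{S_1}},\theta\ell)-\Psi(\alpha\one_{\nS},\theta\ell)
\le W'(u)\,\hat a,
\qquad\text{where }\hat a=\E\big[(\alpha-\theta\ell)^+\one_{S_2}\big].
\end{equation}
Note that $a_2\le\hat a+\theta\ell$ and $0\le\hat a\le a$.
Adding~\eqref{eq:stage1} and~\eqref{eq:stage2}, and then using~\eqref{eq:W}
and~\eqref{eq:ab}, we get
\[
4a-\Delta\le1504\,a_1+4\theta\ell+\big(W'(u)+4\big)\hat a
\le(0.1504+0.04+0.5005)\,\ell .
\]
Finally, $2(a+b)\le4a+0.002\,\ell$ by~\eqref{eq:ab}. Altogether,
$2(a+b)-\Delta\le0.6929\,\ell$.
\end{proof}

\subsection{Competitive Analysis}

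Our potential is
\[
\Phi=2\,\E[H]-\eps\psi,\qquad\text{where }\psi=\Psi\big(H,\ \theta\,d(r,y)\big).
\]
We have $\Psi(0,\tau)=0$ for $\tau\ge0$. Thus $\Phi_0=0$, and
Lemma~\ref{lem:psi}(iii) gives $\psi\le1500\,\E[H]$. In particular,
$\Phi\ge\E[H]$ at all times. The left side of~\eqref{eq:step} equals
\begin{equation}\label{eq:lhs}
\Lambda=\big(a+b+2\,\E[H'-H]\big)+\eps(a+b)+\eps(\psi-\psi').
\end{equation}
We bound $\Lambda$ for each of the two possible moves of $\OPT$.

\begin{lemma}\label{lem:switch}
If $\OPT$ switches, then $\Lambda\le2I+0.05\,\eps\,\omega$.
\end{lemma}
\begin{proof}
Here $\omega=d(y,s)$. The servers of $\OPT$ end at distance $\ell$ from each
other, and $|\ell-d(r,y)|\le\omega$. By Lemma~\ref{lem:evolve}(ii) and the
definition of $\Delta$,
\[
\psi'=\Psi\big(\alpha(X)\one_{\nS},\theta\ell\big)
=\Delta+\Psi\big(H+I-\sigma(X)/2,\ \theta\ell\big).
\]
Applying parts (i), (ii) and (iii) of Lemma~\ref{lem:psi} in turn gives
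\[
\psi'\ge\Delta+\psi-5\theta\omega-750\,\E[\sigma(X)].
\]
We substitute this and Lemma~\ref{lem:evolve}(ii) into~\eqref{eq:lhs}:
\[
\Lambda\le2I+\big(\eps(a+b-\Delta)-(a-b)\big)
-(1-750\eps)\,\E[\sigma(X)]+5\theta\eps\omega .
\]
The second term is zero by~\eqref{eq:rule}, and the third is nonpositive.
\end{proof}

\begin{lemma}\label{lem:keep}
If $\OPT$ keeps, then $\Lambda\le2I+0.75\,\eps\,\omega$.
\end{lemma}
\begin{proof}
Here $\omega=\ell$ and $|d(s,y)-d(r,y)|\le\ell$. Let $\tau=\theta\,d(r,y)$. By
Lemma~\ref{lem:evolve}(i) and parts (i) and (ii) of Lemma~\ref{lem:psi},
\begin{equation}\label{eq:keep1}
\psi'=\Psi\big(I+Y,\ \theta\,d(s,y)\big)\ge\Psi(Y,\tau)-5\theta\ell .
\end{equation}
Recall that $Y=0$ on $S$ and $Y=H-\beta(X)$ on $\nS$. Since $\tau\ge0$,
\begin{equation}\label{eq:keep2}
\big|(H-\tau)^+-(Y-\tau)^+\big|\le H\one_S+\beta(X)\one_{H>\tau}.
\end{equation}

Stage 1 pays for the last term. Let $x$ be a point with $h(x)>\tau$.
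By~\eqref{eq:detour}, $d(x,r)\le(1+1/\theta)h(x)=101\,h(x)$. Stage 1 guarantees
that $p(x)\,d(x,r)\ge\kappa\beta(x)$. Therefore
$\beta(x)\le1.01\cdot10^6\,p(x)h(x)$, and
\[
\E\big[\beta(X)\one_{H>\tau}\big]\le1.01\cdot10^6\,\E[H\one_S].
\]
We have $1500\,(1+1.01\cdot10^6)\,\eps<2$. Hence \eqref{eq:keep1},
\eqref{eq:keep2} and Lemma~\ref{lem:psi}(iii) imply
\[
\eps(\psi-\psi')\le2\,\E[H\one_S]+5\theta\eps\ell .
\]
We substitute this and Lemma~\ref{lem:evolve}(i) into~\eqref{eq:lhs}. The terms
$\E[H\one_S]$ cancel, and by~\eqref{eq:rule} and Lemma~\ref{lem:key},
\begin{align*}
\Lambda&\le2I+(a-b)+\eps(a+b)+0.05\,\eps\ell\\
&=2I+\eps\big(2(a+b)-\Delta\big)+0.05\,\eps\ell
\ \le\ 2I+0.75\,\eps\ell .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
Lemmas~\ref{lem:switch} and~\ref{lem:keep} establish~\eqref{eq:step} with
$\eta=0.75\,\eps$. By Lemma~\ref{lem:sum}, the competitive ratio of \Sweep{} is
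at most
\[
\frac{2+1.5\,\eps}{1+\eps}=2-\frac{\eps}{2(1+\eps)}<2-10^{-10},
\]
and the additive term is $D$.
\end{proof}

\section{Reduction from Integral 2-Server to Fractional 2-Server}

It remains to serve the requests with two whole servers. Given a fractional
algorithm, the randomized algorithm acts as follows in step $t$.
\begin{itemize}
\item It computes $p_t$ and $\mu_t$ from the requests seen so far.
\item If its idle server is at $x$, it switches with probability $p_t(x)$, using
a fresh coin. Otherwise it keeps.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Fix a request sequence. This fixes every $p_t$ and $\mu_t$, since neither depends
on the coins. We claim that the idle position after step $t$ has law $\mu_t$.
This is true for $t=0$. If it is true for $t-1$, then the idle position and the
event of switching have the same joint law as $X$ and $S$ in
Section~\ref{sec:prelim}. So the new idle position has the law of $X'$, which is
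$\mu_t$. For the same reason, the expected cost of the step is
$\E[d(X,s)\one_S+\ell\,\one_{\nS}]$, which is its fractional cost.
\end{proof}

Applying this reduction to \Sweep{} proves Theorem~\ref{thm:main}. The measure
$\mu_t$ has at most $t+1$ atoms, so each request is handled by sorting them and
solving the one-variable equation~\eqref{eq:rule}. The algorithm uses no property
of the space other than the distances among the initial and requested points.

\end{document}
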